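\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
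\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Flat direct images and finiteness of minimal models]{Flat pluricanonical direct images and finiteness of polarized minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective klt pair with semiample log canonical class has only finitely many polarized crepant birational models of bounded degree, in every dimension and every Kodaira dimension. For Calabi--Yau pairs this is a prediction of the cone conjecture. We also prove that, in a smooth family, the fibers birational to a given good minimal model form a Zariski closed set. Both results hold because a Zariski dense set of birational fibers forces the direct images of the relative pluricanonical bundles to be flat. Finally, we show that the determinants of these direct images are semiample, so that their flat directions are the fibers of a morphism.
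\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f:(X,\Delta)\to S$ be a family of complex projective klt pairs. The direct images
\[\cF_m:=f_\star\cO_X\big(m(K_{X/S}+\Delta)\big)\]
carry the Narasimhan--Simha pseudo-norm $\|u\|=\int_{X_s}|u|^{2/m}$, which is positively curved, cf.\ \cite{BP08,PT18}. Cao, Guenancia and P\u aun \cite{CGP} extended Berndtsson's curvature formula \cite{Ber09} to singular metrics, in part to understand the directions in which such direct images are flat. For families of good minimal models, Kawamata \cite{Kaw85} showed that these are the directions in which the birational type of the fiber does not move.

\medskip
\noindent Here we answer two global questions about the leaves formed by the flat directions. Can one birational class occupy infinitely many leaves? Are the leaves the fibers of a morphism?

A \emph{good minimal model} is a projective klt pair $(Y,B)$, with $B$ an effective $\Q$-divisor, such that $K_Y+B$ is semiample. A birational map between two pairs is \emph{crepant} if their log canonical divisors agree on a common resolution. A \emph{polarization} is the numerical class of an ample line bundle. Our main result is the following.

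\begin{bigthm}\label{thmA}
Let $(Y,B)$ be a good minimal model of dimension $n$ and let $v>0$. Up to isomorphism, there are only finitely many triples $(Y',B',L)$ such that
\begin{enumerate}[label=$\bullet$]
\item $(Y',B')$ is a good minimal model crepant birational to $(Y,B)$;
\item $L$ is a polarization of $Y'$ with $(K_{Y'}+B'+L)^n\le v$.
\end{enumerate}
\end{bigthm}

\noindent Thus the minimal models in such a birational class are finite in number as soon as they form a bounded family. Already for $Y'=Y$ the theorem produces automorphisms out of numerical data.

\begin{cor}\label{corAut}
The group $\Aut(Y,B)$ has finitely many orbits on the set of polarizations with $(K_Y+B+L)^n\le v$. Its image has finite index in the group of automorphisms of the lattice $N^1(Y)$ which preserve the top intersection form, the ample cone and the class of $K_Y+B$.
\end{cor}

\noindent When $K_Y+B\sim_\Q0$, these statements are predicted by the cone conjecture of Morrison, Kawamata and Totaro \cite{Mor93,Kaw97,Tot10}. Finiteness theorems of this kind are due to Narasimhan--Nori for abelian varieties \cite{NN81}, to Sterk for K3 surfaces \cite{Ste85} and to Szendr\H oi for Calabi--Yau threefolds \cite{Sze99}; see \cite{Huy18} for hyperk\"ahler manifolds. In positive Kodaira dimension, finiteness of minimal models is known for varieties of general type \cite{BCHM}, for threefolds \cite{Kaw97}, and in cases where the relative cone conjecture is available, e.g.\ \cite{FHS}. To our knowledge Theorem~\ref{thmA} is the first result with no restriction on the dimension or on the fibers of the Iitaka fibration. We do not remove the bound on the degree, so the cone conjecture itself is not proved here.

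\medskip
\noindent The next statement concerns families whose fibers need not be minimal.

\begin{bigthm}\label{thmB}
Let $\cX\to T$ be a smooth projective family with connected fibers over a variety, and let $Y$ be a terminal projective variety with $K_Y$ semiample. Then
\[\{t\in T\;;\;X_t\text{ is birational to }Y\}\]
is Zariski closed in $T$.
\end{bigthm}

\noindent For an arbitrary $Y$ this set is a countable union of closed subsets \cite{KT19}. For $Y=\PP^4$ it can be dense and different from $T$ \cite{HPT18}. Given the abundance theorem announced in \cite{OAI}, which we do not use, Theorem~\ref{thmB} applies to every non-uniruled birational class.

\medskip
\noindent We turn to the second question. The hypotheses below can be achieved after an alteration of the base whenever the general fiber has a good minimal model, cf.\ Section~\ref{sec:setup}.

\begin{bigthm}\label{thmC}
Let $f:(X,\Delta)\to S$ be a locally stable projective family with connected fibers over a projective manifold. Assume that $K_{X/S}+\Delta$ is $f$-semiample and that the locus $S^\circ\subset S$ of klt fibers is not empty. Then for all sufficiently divisible $m$ the sheaf $\cF_m$ is locally free, and the following hold.
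\begin{enumerate}[label=(\roman*)]
\item The line bundle $\det\cF_m$ is semiample.
\item A curve $C\subset S$ meeting $S^\circ$ satisfies $\det\cF_m\cdot C=0$ if and only if the family over some finite cover of $C$ is crepant birational to a product.
\item The bundle $\cO_{\PP(\cF_m)}(1)$ has no stable base point over $S^\circ$.
\end{enumerate}
\end{bigthm}

\noindent For fibers of log general type, (i) is the projectivity of the moduli space of stable pairs \cite{Fuj18,KP17}. For Calabi--Yau fibers it is the b-semiampleness theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}. We use both results, and the new case is that of intermediate Kodaira dimension. In Kodaira dimension one, related projective moduli spaces are constructed in \cite{HH25,Hat26,IZ26}. Statement (iii) fails for $m=1$ \cite{CD17}, and it can fail over $S\setminus S^\circ$ \cite{Kee99}. Theorems~\ref{thmA} and~\ref{thmB} do not depend on the preprint \cite{BFMT}.

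\medskip
$\bullet$ \textbf{Strategy of the proof}

\noindent Suppose that a Zariski dense set of fibers of a family is birational to $Y$. The birational maps have unbounded degree, so they cannot be spread out. Their action on pluricanonical forms can: it defines points in the frame bundle of $\cF_m$, and we take the Zariski closure of these points. Over this closure $\cF_m$ has a tautological frame, whose norms are constant on a Zariski dense set.

The norm is not an algebraic function, so this alone does not give flatness. We therefore extract an $m$-th root of each section, as in \cite{Kaw85}. The birational maps give isometric embeddings of one fixed lattice into the cohomology of the resulting covers. These embeddings are Hodge classes of \emph{fixed} norm, and the theorem of Cattani--Deligne--Kaplan \cite{CDK} then shows that the frame is flat. Flatness implies birational triviality, by a theorem of Ambro and a descent argument. The use of periods in such finiteness questions is the idea of \cite{Sze99,Huy18}, and the use of the pseudo-norms as birational invariants is that of Chi--Yau \cite{CY08}.

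For Theorem~\ref{thmC}, we replace the moduli part on the relative canonical model by a general divisor, in the spirit of \cite{Amb05,HH25}. This gives a family of stable pairs near any chosen point of $S$. Sections coming from the moduli space of stable pairs then extend to all of $S$.

\medskip
$\bullet$ \textbf{Organization of the paper}
\begin{enumerate}[label=$\circ$]
\item Section~\ref{sec:setup} fixes the set-up and describes $\cF_m$ by a growth condition.
\item Section~\ref{sec:hodge} contains the Hodge-theoretic step (Proposition~\ref{rigid}).
\item Section~\ref{sec:flat} passes from flatness to birational triviality (Proposition~\ref{product} and Theorem~\ref{dense}), and proves Theorems~\ref{thmA} and~\ref{thmB}.
\item Section~\ref{sec:semi} proves Theorem~\ref{thmC}.
\end{enumerate}

\section{Set-up and notation}\label{sec:setup}

Varieties are irreducible and defined over $\C$. To \emph{shrink} a variety is to replace it by a dense Zariski open subset. Boundaries are effective $\Q$-divisors, and $\PP(\cdot)$ denotes the space of rank one quotients.

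If $u$ is a rational $m$-canonical form on a projective variety, then $|u|^{2/m}$ is a measure, and we denote its mass by $\|u\|$. This number is a birational invariant. It is finite if $u$ is a section of $m(K_Y+B)$ with $(Y,B)$ klt.

\begin{setup}\label{setup}
Let $f:X\to S$ be a surjective morphism with connected fibers from a normal projective variety to a projective manifold, and let $\Delta$ be a boundary with $K_X+\Delta$ $\Q$-Cartier. We assume the following.
\begin{enumerate}[label=(A.\arabic*)]
\item The family is locally stable: $f$ is flat, and the pairs $(X_s,\Delta_s)$ are well defined and semi-log canonical.
\item The open set $S^\circ$ over which the fibers are klt is not empty.
\item The divisor $K_{X/S}+\Delta$ is $f$-semiample.
\end{enumerate}
We consider $\cF_m$ only when $m\Delta$ is integral. It is reflexive, as $f$ is equidimensional.
\end{setup}

\noindent$\bullet$ \emph{Local stability.}
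Let $D$ be a sum of $\dim S$ smooth divisors crossing normally at a point $s$. By \cite[Thm.~4.54, Cor.~4.55]{Kol23}, a projective morphism $f:(X,\Delta)\to S$, with $X$ normal and $K_X+\Delta$ $\Q$-Cartier, satisfies
\begin{equation}\label{crit}
f\text{ is locally stable near }s\iff(X,\Delta+f^\star D)\text{ is log canonical near }X_s.
\end{equation}
In particular, in Set-up~\ref{setup} every log canonical center dominates $S$, so $(X,\Delta)$ is klt. The set-up is preserved by base change to any projective manifold whose image meets $S^\circ$.

\medskip
\noindent$\bullet$ \emph{How the set-up is obtained.}
Let $(\cX,\cD)\to T$ be a log smooth projective family of klt pairs which has a good minimal model over $T$. By weak semistable reduction \cite{AK00}, over a smooth projective alteration $S$ of a compactification of $T$ there is a toroidal model $W\to S$, flat with reduced fibers, whose toroidal boundary contains the preimage of $\cD$. With its horizontal toroidal boundary, this model is locally stable.

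Replace $W$ by a small $\Q$-factorialization, and let $\Delta_W$ be the horizontal positive part of the crepant pull-back of $\cD$. Then $(W,\Delta_W)$ is klt and locally stable over $S$. It has a good minimal model $(X,\Delta)$ over $S$ by \cite[Thm.~1.1]{HX13}. Discrepancies do not decrease in passing to this model, so it is locally stable by \eqref{crit}. Hence it satisfies Set-up~\ref{setup}. Its general fiber is crepant birational to the minimal models of the corresponding fiber of $(\cX,\cD)$.

\begin{lemme}\label{growth}
In Set-up~\ref{setup}, let $P\subset S$ be a prime divisor with local equation $t$, and let $u$ be a rational section of $\cF_m$. Then $u$ has no pole along $P$ if and only if, for every $c<1$, the function $\|u_s\|\cdot|t(s)|^{-2c}$ is integrable near a general point of $P$.
\end{lemme}

\begin{proof}
Let $\omega$ be a local generator of $K_S$. By Fubini's theorem, the integral in question is the integral of $|u\otimes\omega^m|^{2/m}|t|^{-2c}$ on the total space. The pair $(X,\Delta+cf^\star P)$ is klt over a general point of $P$, so the integral converges if $u$ has no pole. If $u$ has a pole along $P$, then it has a pole along a component of the reduced divisor $f^\star P$, and the integral diverges for $c\ge1-1/m$.
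\end{proof}

\begin{cor}\label{extend}
In Set-up~\ref{setup}, let $V$ be a vector space and let $e:V\otimes\cO\to\cF_m$ be an isomorphism over a dense open subset of $S^\circ$. Assume that $\|e(v)_s\|$ is independent of $s$ for every $v\in V$. Then $e$ extends to an isomorphism over $S$.
\end{cor}

\begin{proof}
The function $v\mapsto\|e(v)_s\|$ is continuous, homogeneous of degree $2/m$ and positive away from $0$. It is therefore comparable to $|v|^{2/m}$ for any norm on $V$. By Lemma~\ref{growth}, a rational function $v$ on $S$ with values in $V$ has a pole along a prime divisor exactly when $e(v)$ does. So $e$ is an isomorphism in codimension one, and both sheaves are reflexive.
\end{proof}

\section{A rigidity property of the pseudo-norm}\label{sec:hodge}

\subsection{Two facts from Hodge theory}
Let $W$ be a projective manifold of pure dimension $n$, possibly disconnected. We denote by $\Tr(W)$ the smallest saturated Hodge substructure of $H^n(W,\Z)/\mathrm{torsion}$ whose complexification contains $H^{n,0}(W)$. We endow it with the cup product.

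\begin{lemme}\label{trans}
The lattice $\Tr(W)$ is contained in the primitive cohomology of every ample class. A birational map $W'\dashrightarrow W$ induces a Hodge isometry $\Tr(W)\to\Tr(W')$, which is the usual pull-back on holomorphic $n$-forms.
\end{lemme}

\begin{proof}
The primitive cohomology is a saturated Hodge substructure containing $H^{n,0}$, which gives the first claim. For the second we may assume that the map is a morphism $\pi$. Then $\pi^\star$ preserves cup products, and $H^n(W',\Z)=\pi^\star H^n(W,\Z)\oplus\ker\pi_\star$. The first summand contains $H^{n,0}(W')$ after complexification, so $\Tr(W')=\pi^\star\Tr(W)$.
\end{proof}

\begin{thm}[{\cite[Thm.~1.1]{CDK}}]\label{cdk}
Let $\mathbb W$ be an integral variation of Hodge structure of weight $0$ on a smooth variety $T$, polarized by $Q$, and let $r>0$. The pairs $(t,a)$, where $a\in\mathbb W_t$ is integral of type $(0,0)$ and $Q(a,a)\le r$, form a scheme which is finite over $T$.
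\end{thm}

\subsection{From a dense set to an open set}

\begin{proposition}\label{rigid}
Let $\cX\to T$ be a smooth projective family with connected fibers over a variety, and let $u$ be a rational section of $mK_{\cX/T}$. Let $w\ne0$ be a rational $m$-canonical form on a projective variety $Y$, with $\|w\|<\infty$. Assume that for every $t$ in a Zariski dense set $\Sigma\subset T$ there is a birational map $\phi_t:X_t\dashrightarrow Y$ with $\phi_t^\star w=u_t$. Then $\|u_t\|=\|w\|$ for all $t$ in a dense Zariski open subset of $T$.
\end{proposition}

\begin{proof}
Set $n:=\dim Y$.

\smallskip
$\bullet$ \emph{Step 1. Cyclic covers.}
Over the open set where $Y$ is smooth and $w$ has neither zeros nor poles, the equation $\sigma^m=w$ defines an \'etale cover of degree $m$ inside the total space of $K_Y$. Let $\wt Y$ be a smooth projective compactification of this cover, and let $\sigma_Y$ be the tautological $n$-form. We have $\int_{\wt Y}|\sigma_Y|^2=m\|w\|<\infty$, so $\sigma_Y$ is holomorphic.

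We apply the same construction to $u$. After shrinking $T$ to a smooth variety, we get a smooth projective morphism $q:\wt\cX\to T$ and a rational relative $n$-form $\sigma$ with
\begin{equation}\label{mass}
\int_{\wt X_t}|\sigma_t|^2=m\|u_t\|.
\end{equation}
For $t\in\Sigma$, the map $\phi_t$ lifts to a birational map $\wt X_t\dashrightarrow\wt Y$ which pulls $\sigma_Y$ back to $\sigma_t$. So $\sigma_t$ is holomorphic for a dense set of $t$. Hence $\sigma$ has no horizontal pole, and we may assume that it is regular.

\smallskip
$\bullet$ \emph{Step 2. Hodge classes of fixed norm.}
Let $\mathbb V$ be the primitive part of $R^nq_\star\Z/\mathrm{torsion}$ for a relatively ample class. Both $\mathbb V$ and $\Tr(\wt Y)$ are polarized by the cup product, up to a common sign. Therefore
\[\mathbb W:=\Hom\big(\Tr(\wt Y),\mathbb V\big)\]
is a variation of weight $0$, polarized by $Q(a,b)=\mathrm{trace}(a^\dagger b)$, where $a^\dagger$ is the adjoint for the cup products. A fixed multiple of $Q$ is integral.

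For $t\in\Sigma$, Lemma~\ref{trans} gives an isometric embedding of Hodge structures $\iota_t:\Tr(\wt Y)\to\mathbb V_t$. It is an integral class of type $(0,0)$ in $\mathbb W_t$, and
\begin{equation}\label{iota}
Q(\iota_t,\iota_t)=\operatorname{rank}\Tr(\wt Y),\qquad\iota_t(\sigma_Y)=\sigma_t.
\end{equation}
By Theorem~\ref{cdk}, the points $(t,\iota_t)$ lie on a scheme finite over $T$. Their Zariski closure has an irreducible component $T_1$ which surjects onto $T$, and those of the points that lie on $T_1$ are dense in it.

\smallskip
$\bullet$ \emph{Step 3. Flatness.}
We shrink $T_1$ to its smooth locus. The pull-back of $\mathbb W$ to $T_1$ has a tautological flat section $\iota$. Thus $\iota(\sigma_Y)$ is a single-valued flat section of the pull-back of the algebraic de Rham bundle $\mathcal H^n_{\rm dR}(\wt\cX/T)$. The Gauss--Manin connection has regular singularities, so this section is algebraic \cite{Del70}. The section $\sigma$ is algebraic too. By \eqref{iota} they agree on a Zariski dense set, hence everywhere.

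It follows that $\sigma$ is flat on $T_1$. The left-hand side of \eqref{mass} is a constant multiple of the cup product of $\sigma_t$ and $\overline{\sigma_t}$, so it is constant on $T_1$. Its value at the points coming from $\Sigma$ is $m\|w\|$.
\end{proof}

\section{Flat direct images and applications}\label{sec:flat}

\subsection{Flatness and birational triviality}
We use the following result of Ambro.

\begin{thm}[{\cite[Thm.~3.3, Prop.~4.4, Prop.~4.6]{Amb05}}]\label{ambro}
Let $(X,\Delta)$ be a projective klt pair, and let $X\to S$ be a surjective morphism with connected fibers onto a projective manifold, such that $K_{X/S}+\Delta\sim_\Q0$. After a finite \'etale base change, the pair $(X,\Delta)$ is isomorphic to a product $(F,\Delta_F)\times U$ over a dense open set $U\subset S$. Moreover $\Aut^0(F,\Delta_F)$ is an abelian variety.
\end{thm}

\noindent For $\Delta=0$ and canonical fibers, the next statement is essentially due to Kawamata \cite{Kaw85}. We give a proof because we need arbitrary klt boundaries.

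\begin{proposition}\label{product}
In Set-up~\ref{setup}, assume that for some $m$ there is an isomorphism of graded algebras $\bigoplus_k\cF_{km}\simeq R\otimes_\C\cO_S$. Then, after a finite \'etale base change, $(X,\Delta)$ is crepant birational over $S$ to $(X_o,\Delta_o)\times S$ for some $o\in S^\circ$.
\end{proposition}

\begin{proof}
Set $Z_0:=\Proj R$. The relative canonical model is $Z_0\times S$. After replacing $m$ by a multiple, we get a morphism $g:X\to Z_0$ such that $(g,f):X\to Z_0\times S$ has connected fibers and $m(K_{X/S}+\Delta)\simeq g^\star\cO(1)$. A non-zero section $x$ of $\cO(1)$ defines a rational section $u$ of $mK_{X/S}$ with
\begin{equation}\label{divu}
\dv(u)=g^\star\dv(x)-m\Delta.
\end{equation}
The same formula holds for $u_o$ on a general fiber $X_o$. It is therefore enough to find a birational map $X_o\times S\dashrightarrow X$ over $Z_0\times S$ which pulls $u$ back to $u_o$.

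\smallskip
$\bullet$ \emph{Step 1. A trivialization over a finite extension.}
Let $\K:=\C(Z_0)$, and let $X_\K\to S_\K$ be the generic fiber of $g$. Theorem~\ref{ambro} applies to this morphism over $\overline\K$, a field which is abstractly isomorphic to $\C$. Every finite \'etale cover of $S_{\overline\K}$ comes from $S$. After a finite \'etale base change of $S$, we thus find a finite Galois extension $\K'/\K$ with group $G$, and a dense $G$-stable open set $U\subset S_{\K'}$ over which the pair $(X_{\K'},\Delta_{\K'})$ is a product.

Choose a general $o\in S(\C)$, so that $o\in U$. Let $(F,\Delta_F)$ be the fiber of $X_\K$ at $o$. It is defined over $\K$, and we normalize the trivialization
\[\psi:(F,\Delta_F)_{\K'}\times U\longrightarrow(X_{\K'},\Delta_{\K'})|_U\]
to be the identity at $o$.

\smallskip
$\bullet$ \emph{Step 2. Descent.}
For $\gamma\in G$, the map $a_\gamma:=\psi^{-1}\circ{}^\gamma\psi$ is a family of automorphisms of $(F,\Delta_F)$ parametrized by $U$, equal to the identity at $o$. So it takes values in the abelian variety $\cA:=\Aut^0(F,\Delta_F)$, and it factors through the Albanese map of $(S,o)$. Thus $(a_\gamma)$ is a cocycle with values in the $G$-module $\Hom(\Alb(S)_{\K'},\cA_{\K'})$. Setting $\beta:=\sum_\gamma a_\gamma$, the cocycle relation gives
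\[|G|\,a_\gamma=\beta-{}^\gamma\beta.\]

Let $S_1\to S$ be the \'etale cover induced by multiplication by $|G|$ on $\Alb(S)$, or rather its component through $(o,0)$. Let $\alpha:S_1\to\Alb(S)$ be the projection. On $S_1$ the cocycle becomes $(\beta-{}^\gamma\beta)\circ\alpha$. Hence the composition of $\psi$ with the family of automorphisms $\beta\circ\alpha$ is $G$-invariant, and it is still the identity at the base point. Replacing $S$ by $S_1$, we may assume that $\psi$ is defined over $\K$. It is then a birational map $X_o\times S\dashrightarrow X$ over $Z_0\times S$.

\smallskip
$\bullet$ \emph{Step 3. Crepancy.}
On $X_\K$ we have $\dv(u)=-m\Delta$ by \eqref{divu}. So $\psi^\star u=b\,u_o$, where $b$ is a rational function on $S_\K$ with $b(o)=1$. In other words, $(X_\K,\Delta_\K)$ is crepant birational to $F\times S_\K$ endowed with the pull-backs of $\Delta_F$ and of $-\frac1m\dv(b)$.

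Let $P$ be a prime divisor of $S_\K$. We compute on both models the log canonical threshold of the pull-back of $P$, over the generic point of $P$. On $X_\K$, which is locally stable over $S_\K$ by Bertini's theorem and \eqref{crit}, it equals $1$. On the product it equals $1+\frac1m\operatorname{ord}_P(b)$. Alternatively, the numbers $-\frac1m\operatorname{ord}_P(b)$ are all non-negative because $\Delta$ is effective, and this already forces $\dv(b)=0$. Since $S$ is projective, $b=1$.
\end{proof}

\subsection{Families with a dense set of birational fibers}
Recall that any two minimal models of a klt pair are crepant birational.

\begin{thm}\label{dense}
Let $(Y,B)$ be a good minimal model. Let $p:(\cX,\cD)\to T$ be a log smooth projective family of klt pairs with connected fibers over a smooth variety. Assume that for every $t$ in a Zariski dense set $\Sigma$, the pair $(X_t,D_t)$ has a minimal model which is crepant birational to $(Y,B)$.

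Then there are a smooth variety $T_1$ dominating $T$ and a birational map
\[\Phi:Y\times T_1\dashrightarrow\cX\times_TT_1\]
over $T_1$ which induces, for every $t\in T_1$, a crepant birational map from $(Y,B)$ to each minimal model of $(X_t,D_t)$.
\end{thm}

\begin{proof}
One fiber has a good minimal model, so $(\cX,\cD)$ has a good minimal model over $T$ by \cite[Thm.~1.2]{HMX18}. Write $\cF_m:=p_\star\cO(m(K_{\cX/T}+\cD))$. Choose $m$ sufficiently divisible and shrink $T$. We may then assume that the sheaves $\cF_{km}$ are locally free and commute with base change, and that both $\bigoplus_k\cF_{km}$ and
\[R:=\bigoplus_kR_k,\qquad R_k:=H^0\big(Y,km(K_Y+B)\big),\]
are generated in degree one.

For each $t\in\Sigma$ we choose a crepant birational map as in the hypothesis. It induces an isomorphism of graded algebras from $R$ to the fiber of $\bigoplus_k\cF_{km}$ at $t$. Let $e_t$ be its part of degree one. The points $(t,e_t)$ lie in the frame bundle $\mathrm{Isom}(R_1\otimes\cO_T,\cF_m)$. Let $T'$ be an irreducible component of their Zariski closure which dominates $T$. Those of the points that lie on $T'$ form a Zariski dense set $\Sigma'$.

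We pull the family back to $T'$. The tautological frame gives a surjection $\Sym(R_1)\otimes\cO_{T'}\to\bigoplus_k\cF_{km}$. It kills the relations of $R$ at the points of $\Sigma'$, hence everywhere. Comparing ranks, we obtain an isomorphism of algebras
\[e:R\otimes\cO_{T'}\longrightarrow\bigoplus_k\cF_{km}.\]
For $w\in R_k\setminus\{0\}$, Proposition~\ref{rigid} applies to $u=e(w)$ and $\Sigma'$. It gives
\begin{equation}\label{flat}
\|e(w)_t\|=\|w\|
\end{equation}
on a dense open subset of $T'$ depending on $w$. The left-hand side is continuous in $t$ by dominated convergence, since the family is log smooth with coefficients less than one. So \eqref{flat} holds for all $w$ and all $t\in T'$.

As explained in Section~\ref{sec:setup}, the family has a model $(X,\Delta)\to S$ satisfying Set-up~\ref{setup}, where $S$ is an alteration of a compactification of $T'$. By \eqref{flat} and Corollary~\ref{extend}, the map $e$ extends to an isomorphism of algebras over $S$. By Proposition~\ref{product}, after an \'etale base change $(X,\Delta)$ is crepant birational to $(X_o,\Delta_o)\times S$.

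Let $T_1\subset S$ be a dense open set which maps to $T$, and over which these birational maps and the relative minimal models restrict to the fibers. It contains a point lying over $\Sigma$. Hence $(X_o,\Delta_o)$ is crepant birational to $(Y,B)$, and we obtain $\Phi$ by composition.
\end{proof}

\noindent We also need to know that a polarization cannot vary in a crepantly trivial family.

\begin{lemme}\label{polar}
Let $(Y,B)$ be a good minimal model. Let $\cY\to T$ be a flat projective morphism of varieties, let $\cL$ be a relatively ample line bundle, and let $\Phi:Y\times T\dashrightarrow\cY$ be a birational map over $T$. After shrinking $T$, the following holds. If $Y_t$ and $Y_{t'}$ are normal and carry boundaries for which $\Phi_t$ and $\Phi_{t'}$ are crepant, then $\Phi_{t'}\circ\Phi_t^{-1}$ is an isomorphism of polarized pairs.
\end{lemme}

\begin{proof}
By \cite[Cor.~1.4.3]{BCHM} we may assume that $Y$ is $\Q$-factorial and that all divisors of log discrepancy at most one appear on $Y$. Then $\Phi_t$ and $\Phi_{t'}$ extract no divisor.

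Resolve $\Phi$, and shrink $T$ so that we get a smooth family of common resolutions $p_t:W_t\to Y$, $q_t:W_t\to Y_t$. Set $N_t:=p_{t\star}q_t^\star L_t$. The intersection number of $N_t$ with any $n-1$ divisors on $Y$ is computed on $W_t$, so it is independent of $t$. By the Hodge index theorem, $N_t\equiv N_{t'}$.

Now let $p,q,q'$ be the maps from one resolution $W$ to $Y,Y_t,Y_{t'}$. We have
\[q^\star L_t-q'^\star L_{t'}\equiv E,\]
where $E$ is $p$-exceptional, hence exceptional for both $q$ and $q'$. The divisor $E$ is $q'$-nef and $-E$ is $q$-nef, so $E=0$ by the negativity lemma. Thus $q$ and $q'$ contract the same curves, and they induce an isomorphism $Y_t\to Y_{t'}$ which preserves the polarizations. It preserves the boundaries because it is crepant.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{thmA}]
$\bullet$ \emph{Step 1. Boundedness.}
Fix $m\ge2$ such that $m(K_Y+B)$ is Cartier and base point free, and let $(Y',B',L)$ be as in the statement. On a common resolution, the morphism defined by $|m(K_Y+B)|$ contracts the fibers of the map to $Y'$. So it factors through $Y'$, and $m(K_{Y'}+B')$ is Cartier.

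The divisor $A:=m(K_{Y'}+B')+L$ is ample and Cartier, $A-(K_{Y'}+B')$ is ample, and $A^n\le m^nv$. By \cite[Thm.~1.1, Lem.~1.2]{Kol93}, the divisor $A':=cA$ is very ample for some $c$ depending only on $n$. Adjunction on a general curve section gives $-K_{Y'}\cdot A'^{n-1}\le(n-1)A'^n+2$. Hence $B'\cdot A'^{n-1}\le nA'^n+2$. So both $Y'$ and the integral divisor $mB'$ have bounded degree, and the triples $(Y',B',A')$ are fibers of a family of finite type. The class of $A'$ determines $L$.

\smallskip
$\bullet$ \emph{Step 2. Conclusion.}
Suppose that there are infinitely many isomorphism classes, and choose one parameter for each of them. Let $T$ be a positive-dimensional component of the Zariski closure of these parameters. We obtain a polarized family $(\cY,\cB,\cL)\to T$ and a Zariski dense set $\Sigma\subset T$ whose fibers are pairwise non-isomorphic triples $(Y',B',A')$.

After shrinking $T$, it is smooth, the family is flat, and there is a simultaneous log resolution $\mu:\cX\to\cY$ with reduced exceptional divisor $E$. Set
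\[\cD:=\mu_\star^{-1}\cB+\Big(1-\frac1{2m}\Big)E.\]
The log discrepancies of $(Y,B)$ are at least $1/m$. So for $t\in\Sigma$, the divisor $K_{X_t}+D_t-\mu^\star(K_{Y_t}+B_t)$ is effective with support $E_t$. Thus a small $\Q$-factorialization of $(Y_t,B_t)$ is a minimal model of $(X_t,D_t)$.

Theorem~\ref{dense} gives a dominant map $T_1\to T$ and a birational map $Y\times T_1\dashrightarrow\cY\times_TT_1$ which is crepant on the fibers over $\Sigma$. Shrink $T_1$ as in Lemma~\ref{polar}. Its image contains two distinct points of $\Sigma$, and the lemma shows that the corresponding triples are isomorphic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corAut}]
The first claim is Theorem~\ref{thmA} with $(Y',B')=(Y,B)$. Let $\Lambda$ be the group of lattice automorphisms in the second claim, and fix a polarization $L$. By the first claim, $\Aut(Y,B)$ has finitely many orbits on $\Lambda\cdot L$. The stabilizer of $L$ in $\Lambda$ preserves a lattice and the convex body $\mathrm{Nef}(Y)\cap(L-\mathrm{Nef}(Y))$, so it is finite. Hence the index is finite.
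\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $T_0$ be an irreducible component of the closure of the set in question. A projective manifold birational to $Y$ has a minimal model crepant birational to $Y$. So Theorem~\ref{dense} applies over the smooth locus of $T_0$, with $\cD=0$, and the family is birationally trivial over a variety $T_1$ dominating $T_0$.

We may assume that $\dim T_0>0$. Given $t\in T_0$, choose a curve through $t$ whose general point lies in the image of $T_1$. Over a smooth finite cover of this curve, the family is birational to the constant family given by a resolution of $Y$. If two smooth proper families over a smooth curve have birational generic fibers, then all their corresponding fibers are birational \cite[Thm.~1]{KT19}. Hence $X_t$ is birational to $Y$.
\end{proof}

\section{Semiampleness of the direct images}\label{sec:semi}

In this section we work in Set-up~\ref{setup}. We write $f=h\circ g$, where $g:X\to Z$ is the relative canonical model and $h:Z\to S$. Thus $K_{X/S}+\Delta\sim_\Q g^\star H$ for an $h$-ample $\Q$-divisor $H$.

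\subsection{Boundaries on the relative canonical model}
We recall the canonical bundle formula \cite[Thm.~0.2]{Amb04}. The semiampleness of its moduli part is the main theorem of \cite{BFMT} on lc-trivial fibrations.

\begin{thm}\label{cbf}
There are a resolution $\pi:Z'\to Z$ and $\Q$-divisors $B',M'$ on $Z'$ such that
\[K_{Z'}+B'+M'=\pi^\star(H+h^\star K_S),\]
the divisor $\pi_\star B'$ is effective, and $M'$ is semiample. Moreover, let $G$ be a $\Q$-Cartier divisor on $Z$. If $(X,\Delta+g^\star G)$ is log canonical over an open subset of $Z$, then $(Z',B'+\pi^\star G)$ is sub-log canonical over that subset.
\end{thm}

\begin{proposition}\label{boundary}
There is an integer $m_0$ with the following property. For every $s\in S$ there is a boundary $\Gamma$ on $Z$ such that
\begin{enumerate}[label=(\roman*)]
\item $m_0\Gamma$ is integral, and $m_0(K_{Z/S}+\Gamma)\sim m_0H$ is Cartier;
\item $(Z,\Gamma)\to S$ is a family of stable pairs over a neighborhood of $s$;
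\item $(Z_s,\Gamma_s)$ is klt if $s\in S^\circ$.
\end{enumerate}
In particular, $h$ is flat with reduced fibers, and its fibers over $S^\circ$ are normal.
\end{proposition}

\begin{proof}
Fix $q\ge2$ with $qM'$ base point free. For $\Theta\in|qM'|$, set $\Gamma:=\pi_\star(B'+\Theta/q)$. Then $K_{Z'}+B'+\Theta/q=\pi^\star(K_Z+\Gamma)$, and (i) holds with $m_0$ independent of $\Theta$.

Let $D$ be as in \eqref{crit}. By Theorem~\ref{cbf}, the pair $(Z',B'+\pi^\star h^\star D)$ is sub-log canonical over a neighborhood of $s$. Choose $\Theta$ general on a log resolution of this pair. Adding $\Theta/q$ keeps the pair sub-log canonical and creates no new log canonical place. Hence $(Z,\Gamma+h^\star D)$ is log canonical near $Z_s$, and (ii) follows from \eqref{crit}.

Assume that $s\in S^\circ$. Then $X_s$ and $Z_s$ are irreducible. Let $G$ be any effective Cartier divisor on $Z$ which does not contain $Z_s$. For small $\ep>0$ the pair $(X_s,\Delta_s+\ep g^\star G)$ is klt, so $(X,\Delta+\ep g^\star G+f^\star D)$ is log canonical near $X_s$. By Theorem~\ref{cbf} and the choice of $\Theta$, no log canonical center of $(Z,\Gamma+h^\star D)$ meeting $Z_s$ lies in $G$. By \eqref{crit} again, $(Z_s,\Gamma_s+\ep G|_{Z_s})$ is semi-log canonical for small $\ep$. We may take $G$ to contain the non-klt locus of $(Z_s,\Gamma_s)$, so this locus is empty.
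\end{proof}

\noindent It follows that for sufficiently divisible $m$ the sheaf $\cF_m\simeq h_\star\cO_Z(mH)$ is locally free. Its formation commutes with base change to any smooth projective curve $C\to S$ whose image meets $S^\circ$. Indeed, this holds for $h_\star\cO_Z(mH)$ by flatness; the variety $Z_C$ is normal; and $X_C\to Z_C$ has connected fibers.

\subsection{A few results on stable pairs}
The stable pairs of Proposition~\ref{boundary} have fixed dimension and volume, and their coefficients lie in $\frac1{m_0}\Z$. Stable pairs with these invariants form a proper Deligne--Mumford stack with projective coarse space \cite[Thm.~8.2]{Kol23}. Let $T$ be a normal projective scheme with a finite surjective map to this stack. If $Z=S$, we take $T$ to be a point. Let $T^\circ\subset T$ be the locus of klt fibers.

We denote by $\cE_m$ the direct image of the $m$-th relative log canonical bundle of the family over $T$. For sufficiently divisible $m$ it is locally free, it commutes with base change, and it generates the algebra $\bigoplus_k\cE_{km}$. Fix an ample line bundle $A$ on $T$. We use two positivity results.
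\begin{enumerate}[label=(B.\arabic*)]
\item\label{B1} For sufficiently divisible $m$, the bundle $\cE_m$ is nef \cite{Fuj18} and $\det\cE_m$ is ample \cite{KP17,PX17}.
\item\label{B2} Let $V$ be the normalization of a subvariety of $T$ which meets $T^\circ$. If $m$ is sufficiently divisible, depending on $V$, then for some $a>0$ the pull-back of $\Sym^a\cE_m\otimes A^{-1}$ to $V$ is generically generated by its sections \cite[Thm.~8.1]{KP17}.
\end{enumerate}

\begin{lemme}\label{bplus}
For sufficiently divisible $m$, the augmented base locus of $\cO_{\PP(\cE_m)}(1)$ lies over $T\setminus T^\circ$.
\end{lemme}

\begin{proof}
Let $T_m\subset T$ be the image of this locus. A point lies outside $T_m$ if and only if some $\Sym^a\cE_m\otimes A^{-1}$ is generated by its sections at that point \cite[\S6]{FM21}. This property passes to symmetric powers and to quotients \cite[\S2.3]{Vie95}, so $T_{km}\subset T_m$. By noetherianity, we can choose $m$ such that $T_{km}=T_m$ for all $k$.

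Suppose that a component $V$ of $T_m$ meets $T^\circ$. We may replace $m$ by a multiple for which \ref{B2} holds on $V$. Let $x$ be a general point of $V$. The augmented base locus of a nef line bundle is the union of the subvarieties on which it is not big \cite{Bir17}. So there is a subvariety $W\subset\PP(\cE_m)$, meeting the fiber over $x$, on which $\cO(1)$ is not big.

The image of $W$ lies in $T_m$ and contains $x$, hence it lies in $V$. By \ref{B2}, the bundle $\cO(a)\otimes A^{-1}$ has a non-zero section on a finite cover of $W$. Since $\cO(1)\otimes A^c$ is ample for large $c$, the bundle $\cO(1)$ is big on $W$. This is a contradiction.
\end{proof}

\subsection{Extension of sections}
From now on $m$ is a multiple of $m_0$ for which \ref{B1} and Lemma~\ref{bplus} hold, and for which $\cF_m$ and $\cE_m$ have the properties listed above. We also assume that $\cF_m$ generates $\bigoplus_k\cF_{km}$.

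Fix $s\in S$, and let $\Gamma$ be as in Proposition~\ref{boundary}. Let $U$ be a neighborhood of $s$ over which $(Z,\Gamma)$ is stable. Over a finite cover of $U$ this family is pulled back from $T$. By compactifying, we get a normal projective variety $S'$ and morphisms
\[S\xleftarrow{\ \tau\ }S'\xrightarrow{\ \varphi\ }T,\]
where $\tau$ is surjective and finite over $U$. Over $\tau^{-1}(U)$ we have an isomorphism $\varphi^\star\cE_m\simeq\tau^\star\cF_m$.

\begin{proposition}\label{compare}
This isomorphism extends to a morphism $\varphi^\star\cE_m\to\tau^\star\cF_m$ on $S'$.
\end{proposition}

\begin{proof}
It is enough to work near the generic point of a prime divisor $P\subset S'$. Let $(Z^{\rm st},\Gamma^{\rm st})$ be the stable family induced by $\varphi$. Let $u$ be a local section of $\varphi^\star\cE_m$, and let $\omega$ be a local generator of $K_{S'}+P$. The pair $(Z^{\rm st},\Gamma^{\rm st}+Z^{\rm st}_P)$ is log canonical. Hence the $m$-canonical form $u\otimes\omega^m$ has a pole of order at most $m$ along every divisor over $Z^{\rm st}$.

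The variety $Z_{S'}:=Z\times_SS'$ is birational to $Z^{\rm st}$. Near the generic point of $P$ it is flat over $S'$ with reduced fibers and normal generic fiber, so it is normal there. At the generic point of each divisor of $Z_{S'}$ over $P$, the map to $S'$ is smooth. The bound on the pole therefore says that $u$ is a regular section of $mK_{Z_{S'}/S'}$ at that point.

Since $\Gamma$ is effective, on the smooth locus of $h$ we have a morphism of line bundles
\[\cO(mK_{Z/S})\longrightarrow\cO\big(m(K_{Z/S}+\Gamma)\big)\simeq\cO(mH).\]
So $u$, seen as a section of the pull-back of $mH$, is regular along the divisors over $P$. It is regular on the generic fiber by construction. By normality, it is a section of $\tau^\star\cF_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
(i) Fix $s\in S$ and keep the notation above. By \ref{B1}, some power of $\det\cE_m$ has a section which vanishes nowhere on the finite set $\varphi(\tau^{-1}(s))$. Proposition~\ref{compare} turns it into a section of a power of $\tau^\star\det\cF_m$ which vanishes nowhere on $\tau^{-1}(s)$. Its norm, taken through the Stein factorization of $\tau$, is a section of a power of $\det\cF_m$ on $S$ which does not vanish at $s$.

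\smallskip
(ii) Assume that the family over a finite cover of $C$ is crepant birational to a product. Then the pull-back of $\cF_m$ to that cover is trivial by Corollary~\ref{extend}, so $\det\cF_m\cdot C=0$.

Conversely, assume that $\det\cF_m\cdot C=0$, and take $s\in C\cap S^\circ$. Let $C'$ be the normalization of a curve in $S'$ which dominates $C$. On $C'$, the morphism of Proposition~\ref{compare} is generically an isomorphism, so
\[0\le\deg_{C'}\varphi^\star\cE_m\le\deg_{C'}\tau^\star\cF_m=0.\]
Hence it is an isomorphism on $C'$, and $\varphi(C')$ is a point by \ref{B1}. The algebras $\bigoplus_k\varphi^\star\cE_{km}$ and $\bigoplus_k\tau^\star\cF_{km}$ agree at the generic point of $C'$ and are generated in degree one, so they agree on $C'$. The first one is constant, and Proposition~\ref{product} applies.

\smallskip
(iii) Let $\xi\in\PP(\cF_m)$ lie over $s\in S^\circ$. Its preimages in $\PP(\tau^\star\cF_m)$ determine finitely many points of $\PP(\cE_m)$. They lie over $T^\circ$ by Proposition~\ref{boundary}(iii). By Lemma~\ref{bplus}, some $\Sym^a\cE_m$ has a section which, as a section of $\cO(a)$, vanishes at none of them. Proposition~\ref{compare} maps it to a section of $\cO(a)$ on $\PP(\tau^\star\cF_m)$. The norm of this section to $\PP(\cF_m)$ does not vanish at $\xi$.
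\end{proof}

\begin{remark}
Let $S\to\overline S$ be the contraction defined by $\det\cF_m$. Suppose that the family is polarized over $S^\circ$ and that each polarized fiber occurs only finitely many times. By Theorem~\ref{thmC}(ii) and Lemma~\ref{polar}, no curve meeting $S^\circ$ is contracted. So $\overline S$ is a projective compactification of $S^\circ$, by Zariski's main theorem. It is an analogue, in arbitrary Kodaira dimension, of the Baily--Borel compactification of \cite{BFMT}.
\end{remark}

\end{document}
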